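\documentclass[10pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\def\from{\colon}
\def\Julia{\mathcal{J}}
\def\Rat{\mathrm{Rat}}
\def\rat{\mathrm{rat}}
\def\Triv{\mathrm{Triv}}
\def\QB{\mathcal{QB}}
\def\Cbb{\mathbb{C}}
\def\Rbb{\mathbb{R}}
\def\Zbb{\mathbb{Z}}
\def\Pbb{\mathbb{P}}
\def\Bcal{\mathcal{B}}
\def\Fcal{\mathcal{F}}
\def\Hcal{\mathcal{H}}
\def\Ocal{\mathcal{O}}
\def\Pcal{\mathcal{P}}
\def\Dz{\mathsf{D}}
\def\sltwo{\mathfrak{sl}_2}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

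\title[Non-degeneracy of the Weil--Petersson metric]{Non-degeneracy of the Weil--Petersson metric on the space of Blaschke products and infinitesimal multiplier rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that McMullen's Weil--Petersson semi-norm on the moduli space $\Bcal_d^{fm}$ of fixed-point-marked Blaschke products is non-degenerate in every degree $d\ge2$, as conjectured by He, Lee and Park. More generally, for an arbitrary rational map we determine all first-order deformations that preserve the moduli of the repelling multipliers. As an application, the pressure semi-norm on any hyperbolic component vanishes only on pure bending vectors, at maps whose Julia set lies in a circle. We also show that the Weil--Petersson metric on $\Bcal_d^{fm}$ is not K\"ahler when $d\ge3$.
\end{abstract}

\maketitle

\section{Introduction}
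In Sullivan's dictionary between rational maps and Kleinian groups, Blaschke products correspond to Fuchsian groups and quasi-Blaschke products to quasi-Fuchsian groups. Guided by this analogy, McMullen \cite{McM08} used thermodynamic formalism to define the \emph{Weil--Petersson semi-norm} $\|\cdot\|_{WP}$ on the moduli space $\Bcal_d^{fm}$ of fixed-point-marked Blaschke products of degree $d\ge2$. Ivrii \cite{Ivrii} studied its completion for $d=2$.

The construction leaves open whether a non-zero vector can have length zero. He, Lee and Park conjectured that it cannot \cite[Section 2.2]{HLP24}. In \cite{HLP25} they proved that $\|\vec v\|_{WP}>0$ if $\vec v$ is transverse to the level sets of the attracting multiplier, and for almost every $\vec v$ tangent to these level sets. This settles the case $d=2$. For $d=3$ they obtained non-degeneracy away from a one-parameter family of maps.

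In this paper we prove the conjecture in every degree. The proof needs neither a smooth Julia set nor hyperbolicity, and it leads to an infinitesimal rigidity theorem for all rational maps.

\subsection{Null vectors of pressure semi-norms}
We denote by $\Rat_d$ the space of rational maps of degree $d\ge2$, and by $\rat_d^{fm}$ the space of M\"obius conjugacy classes of such maps with an ordering of their fixed points. The hyperbolic component of $z^d$ in $\rat_d^{fm}$ is the space $\QB_d^{fm}$ of quasi-Blaschke products. Its elements with round Julia set form the real-analytic submanifold $\Bcal_d^{fm}$, of real dimension $2d-2$.

\begin{theorem}\label{thm:WP}
For every $d\ge2$ and every non-zero $\vec v\in T\Bcal_d^{fm}$, we have $\|\vec v\|_{WP}>0$. Thus $\|\cdot\|_{WP}$ is a real-analytic Riemannian metric on $\Bcal_d^{fm}$.
\end{theorem}

Up to a factor $1/2$, the Weil--Petersson semi-norm is the restriction of the \emph{pressure semi-norm} $\|\cdot\|_\Pcal$, which is defined on every hyperbolic component; see Section \ref{sec:pressure}. The latter does have null vectors. Suppose that the Julia set $\Julia(f)$ lies in a circle, so that $f$ commutes with the reflection in this circle. We call a tangent vector at $f$ \emph{real} if it is tangent to the maps commuting with the same reflection. We call it \emph{pure bending} if it is $i$ times a real vector, where $i$ is the complex structure of $\Rat_d$. The same words apply to the images of these vectors in moduli space.

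\begin{theorem}\label{thm:pressure}
Let $[f]\in\rat_d^{fm}$ be hyperbolic, and let $\vec v\in T_{[f]}\rat_d^{fm}$ be non-zero. Then $\|\vec v\|_\Pcal=0$ if and only if $\Julia(f)$ is contained in a circle and $\vec v$ is pure bending. In particular, the null vectors on $\QB_d^{fm}$ are the vectors $i\vec w$ with $\vec w\in T\Bcal_d^{fm}$.
\end{theorem}

This is the counterpart, for all hyperbolic components, of Bridgeman's theorem on quasi-Fuchsian space \cite{Bri10}. For $\QB_d^{fm}$, the null vectors were described in \cite[Theorem 3.8]{HLP24} under the assumption that Theorem \ref{thm:WP} holds. He and Nie \cite{HN} proved positive definiteness on certain hyperbolic components, including the polynomial components other than the central one and the shift locus.

Let $\delta(f)$ be the Hausdorff dimension of $\Julia(f)$. Ransford \cite{Ran93} proved that $\delta$ is plurisubharmonic on hyperbolic components. Theorem \ref{thm:pressure} makes this strict at every point.

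\begin{corollary}\label{cor:psh}
The functions $-1/\delta$, $\log\delta$ and $\delta$ are strictly plurisubharmonic on every hyperbolic component of $\rat_d^{fm}$.
\end{corollary}

\subsection{Infinitesimal multiplier rigidity}
Let $f\in\Rat_d$ be arbitrary. A repelling cycle $C$, of period $|C|$, persists near $f$, and its multiplier $\lambda_C$ is a holomorphic function there. Let $\Triv_f\subset T_f\Rat_d$ be the tangent space to the M\"obius conjugacy class of $f$. If $f$ is a flexible Latt\`es map, let $v_L$ be tangent to the family obtained by deforming its lattice; see Section \ref{sec:deform}. We set
\[
N_f:=\begin{cases}
\Triv_f+\{\text{pure bending vectors}\} & \text{if $\Julia(f)$ lies in a circle,}\\
\Triv_f+\Cbb\, v_L & \text{if $f$ is a flexible Latt\`es map,}\\
\Triv_f & \text{otherwise.}
\end{cases}
\]

\begin{theorem}\label{thm:rigid}
For any $f\in\Rat_d$ with $d\ge2$ and any $v\in T_f\Rat_d$, the following are equivalent.
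\begin{enumerate}
\item $v\in N_f$.
\item $D\log|\lambda_C|(v)=0$ for every repelling cycle $C$.
\item There are an open set $U$ meeting $\Julia(f)$ and constants $\kappa,\kappa'\in\Rbb$ such that
\[
D\log|\lambda_C|(v)=\kappa\log|\lambda_C(f)|+\kappa'|C|
\]
for every repelling cycle $C$ that meets $U$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:coord}
Suppose that $f\in\Rat_d$ is not a flexible Latt\`es map. Then the multipliers of some $2d-2$ repelling cycles are holomorphic coordinates near $f$ on any local transversal to its conjugacy class. If moreover $\Julia(f)$ does not lie in a circle, then the moduli of some $4d-4$ repelling multipliers are real-analytic coordinates there. Near each point of $\Bcal_d^{fm}$, some $2d-2$ repelling multipliers are real-analytic coordinates on $\Bcal_d^{fm}$.
\end{corollary}

\subsection{The K\"ahler property}
He, Lee and Park \cite{HLP25} equipped $\Bcal_d^{fm}$ with a complex structure by simultaneous uniformization. Following a suggestion of Ivrii, they showed that this structure preserves $\|\cdot\|_{WP}$. By Theorem \ref{thm:WP}, the Weil--Petersson metric is therefore Hermitian. On Teichm\"uller space it is K\"ahler \cite{Ahl61}, and the K\"ahler question for metrics of this kind in complex dynamics is raised in \cite[Section 1.1]{HN}. Here the dictionary breaks down.

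\begin{theorem}\label{thm:kahler}
The Weil--Petersson metric on $\Bcal_d^{fm}$ is K\"ahler if and only if $d=2$.
\end{theorem}

\subsection{Related rigidity results}
By work of Shub and Sullivan \cite{SS85}, a Blaschke product is determined by its marked multipliers. Outside the flexible Latt\`es locus, a rational map is determined up to finitely many conjugacy classes by its multipliers (McMullen \cite{McM87}), and even by their moduli (Ji and Xie \cite{JX23}). Gorbovickis \cite{Gor14,Gor26} showed that many prescribed collections of $2d-2$ multipliers are coordinates at a generic point. A finite, or even injective, analytic map can have critical points. So these results do not control the differential at a given map, which is what Theorem \ref{thm:rigid} does.

The linearized conjugacy equation that we use, often called the twisted cohomological equation, is studied for expanding maps of the interval by Grotta-Ragazzo and Smania \cite{GRS}.

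\subsection{Summary of the proofs}
Theorems \ref{thm:WP} and \ref{thm:pressure} follow from Theorem \ref{thm:rigid}, because a null vector satisfies its condition (3).

To prove Theorem \ref{thm:rigid}, we study the velocities of the iterated preimages of a repelling periodic point $p$ in the linearizing coordinate of $p$. We use the periodic orbits that accumulate on a homoclinic orbit of $p$. This device is due to Eremenko and van Strien \cite{EvS11}, and it is also the main tool of \cite{JX23}. Differentiating their multipliers in the parameter, we find that the velocity is a linear function of the position (Proposition \ref{prop:linear}). Apart from the flexible Latt\`es case, the velocity then extends to a holomorphic vector field near $\Julia(f)$.

It remains to see that this field is an infinitesimal M\"obius transformation (Proposition \ref{prop:liouville}). We pair its $\bar\partial$-derivative with quadratic differentials, as in Bers' proof of the Ahlfors finiteness theorem \cite{Bers67}. Pulling back by $f^n$ multiplies the pairing by $d^n$, while the Schwarz lemma keeps it bounded. Hence it vanishes.

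Theorem \ref{thm:kahler} is proved in Section \ref{sec:kahler}, by computing one component of the torsion at $z^d$.

\section{Preliminaries}
In Section \ref{sec:deform} we fix notation for deformations of rational maps. Section \ref{sec:pressure} recalls the two semi-norms, and Section \ref{sec:simul} recalls the complex structure of $\Bcal_d^{fm}$. We use freely that $\Julia(f)$ has no isolated points, and that both the repelling periodic points and the backward orbit of any point of $\Julia(f)$ are dense in it \cite{Mil06}.

\subsection{Deformations of rational maps}\label{sec:deform}
A dot denotes $\partial/\partial t$ at $t=0$, and a prime denotes the derivative in the dynamical variable. We omit the subscript $t$ when $t=0$. Every $v\in T_f\Rat_d$ equals $\dot f$ for a holomorphic family $(f_t)$, and so it is a holomorphic section of $f^*T\Pbb^1$. We say that a vector field $\xi$ \emph{solves $v$ on} a forward invariant set $X$ if
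\begin{equation}\label{eq:tce}
v=\xi\circ f-f'\cdot\xi\qquad\text{on }X.
\end{equation}
Let $\sltwo$ be the space of holomorphic vector fields on $\Pbb^1$. Then $\Triv_f$ consists of the vectors solved on $\Pbb^1$ by an element of $\sltwo$, and $T_f\Rat_d/\Triv_f$ has complex dimension $2d-2$. If $f$ is hyperbolic, this quotient is $T_{[f]}\rat_d^{fm}$.

\begin{lem}\label{lem:iterate}
Let $g_t:=f_t^q$ with $q\ge1$. A continuous vector field $\xi$ that solves $\dot g$ on $\Julia(f)$ also solves $\dot f$ on $\Julia(f)$.
\end{lem}
\begin{proof}
Let $x$ be a repelling periodic point with continuation $x_t$, and choose $n$ such that $G_t:=g_t^n$ fixes $x_t$. By the chain rule $\xi$ solves $\dot G$, so $(1-G'(x))\xi(x)=\dot G(x)$. The velocity $\dot x$ satisfies the same equation, so $\xi(x)=\dot x$. Differentiating $f_t(x_t)=(f(x))_t$ gives \eqref{eq:tce} at $x$. These points are dense in $\Julia(f)$.
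\end{proof}

If $\Julia(f)$ lies in a circle, we may conjugate so that the circle is $\widehat\Rbb=\Rbb\cup\{\infty\}$. Then $f$ sends infinitely many real points to real points, so it has real coefficients. Conjugation of coefficients induces a conjugate-linear involution $v\mapsto\bar v$ of $T_f\Rat_d$, which preserves $\Triv_f$ and whose fixed vectors are the real ones. In this case
\begin{equation}\label{eq:Nf}
N_f=\{v: v+\bar v\in\Triv_f\},\qquad N_f\cap iN_f=\Triv_f .
\end{equation}

A \emph{Latt\`es map} is a map $f$ with $f\circ\wp=\wp\circ A$, where $A$ is affine and $\wp\from\Cbb\to\Pbb^1$ is the quotient map by a discrete cocompact group of orientation-preserving Euclidean isometries. The critical values of $\wp$ are the postcritical points of $f$; see \cite[Section 3]{MilL}. The map is \emph{flexible} if the group is $\{z\mapsto\pm z+\omega:\omega\in\Lambda\}$ for a lattice $\Lambda$, and $A'$ is an integer.

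For a flexible map, $d\bar z/dz$ descends to an invariant Beltrami differential $\mu_L$. Let $w_t$ be the normalized quasiconformal map with Beltrami coefficient $t\mu_L$. We let $v_L$ be the derivative at $t=0$ of $w_t\circ f\circ w_t^{-1}$. It is solved on $\Pbb^1$ by the continuous field $\dot w$, and $\bar\partial\dot w=\mu_L$. The maps in this family are flexible Latt\`es maps. Their multipliers are integers, hence independent of $t$.

\begin{thm}[{\cite[Theorem 1 and the remark after Corollary 1]{EvS11}}]\label{thm:EvS}
Suppose that all repelling periodic points of $f$ in some non-empty relatively open subset of $\Julia(f)$ have real multipliers. Then $\Julia(f)$ lies in a circle or $f$ is a Latt\`es map.
\end{thm}

\subsection{Pressure and Weil--Petersson semi-norms}\label{sec:pressure}
Let $f$ be hyperbolic, with $\infty\notin\Julia(f)$. The pressure $\Pcal$ is a real-analytic function on each space of H\"older functions on $\Julia(f)$. At a potential with equilibrium state $m$, its first derivative is integration against $m$, and its second derivative is the asymptotic covariance $\Cov$. The variance $\Var(\varphi)=\Cov(\varphi,\varphi)$ of a function of mean zero vanishes exactly when $\varphi$ is a coboundary. By Liv\v{s}ic's theorem, this happens exactly when $\varphi$ has sum zero over every cycle. See \cite[Chapters 3 and 4]{PP90}.

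Let $(f_t)$ be an analytic family tangent to $\vec v$, and let $h_t\from\Julia(f)\to\Julia(f_t)$ be the conjugacy close to the identity. The H\"older function $\phi_t:=\log|f_t'\circ h_t|$ and the number $\delta_t:=\delta(f_t)$ depend real-analytically on $t$, and $\Pcal(-\delta_t\phi_t)=0$ \cite{Rue82}. Let $m$ be the equilibrium state of $-\delta\phi$, and let $\chi:=\int\phi\,dm>0$. For real $t$, differentiation gives
\begin{equation}\label{eq:mean}
\dot\delta\,\chi+\delta\int\dot\phi\,dm=0 .
\end{equation}
The pressure semi-norm is defined by
\[
\|\vec v\|_\Pcal^2:=\frac{\Var(\dot\delta\phi+\delta\dot\phi)}{\delta\chi}.
\]
On $\Bcal_d^{fm}$ we have $\delta\equiv1$ and $\|\cdot\|_{WP}=\frac12\|\cdot\|_\Pcal$; see \cite[Theorems 1.6, 1.7 and 2.6]{McM08} and \cite[Section 2.2]{HLP24}.

\subsection{The complex structure of $\Bcal_d^{fm}$}\label{sec:simul}
The following is used only in Section \ref{sec:kahler}. Let $\Hcal_d^{fm}$ be the hyperbolic component of $z^d$ in the space of fixed-point-marked polynomials, and let $K(P)$ be the filled Julia set of $P$.

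\begin{thm}[{\cite[Theorem 3.2, Definition 3.3, Proposition 4.6]{HLP25}}]\label{thm:HLP}
There is a biholomorphism $\Theta\from\Hcal_d^{fm}\times\overline{\Hcal_d^{fm}}\to\QB_d^{fm}$ with the following properties.
\begin{enumerate}
\item On its first Fatou component, $\Theta(P,Q)$ is conformally conjugate to $P$ on $\operatorname{int}K(P)$. On the second, it is anti-conformally conjugate to $Q$ on $\operatorname{int}K(Q)$.
\item The map $P\mapsto\Theta(P,P)$ is a diffeomorphism onto $\Bcal_d^{fm}$. The complex structure that it induces on $\Bcal_d^{fm}$ preserves $\|\cdot\|_{WP}$.
\end{enumerate}
\end{thm}

In the construction of $\Theta$, the Beltrami coefficient attached to $z^d$ is zero. Hence $\Theta(P,z^d)=P$, and $\Theta(z^d,Q)$ is the conjugate of $Q$ by $z\mapsto1/\bar z$.

\section{Infinitesimal multiplier rigidity}\label{sec:rigid}
The goal of this section is Theorem \ref{thm:rigid}. In Section \ref{sec:liouville} we show that a vector solved by a holomorphic field near the Julia set is trivial. In Sections \ref{sec:poincare} and \ref{sec:velocity} we construct a solution from the hypothesis on multipliers. The proof is completed in Section \ref{sec:proofrigid}.

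\subsection{Holomorphic solutions near the Julia set}\label{sec:liouville}

\begin{prop}\label{prop:liouville}
Let $f\in\Rat_d$ and $v\in T_f\Rat_d$. Suppose that $v$ is solved on $\Julia(f)$ by a vector field $\xi$ that is holomorphic in a neighborhood of $\Julia(f)$. Then $v\in\Triv_f$.
\end{prop}
\begin{proof}
It suffices to show that $\xi$ agrees on $\Julia(f)$ with an element of $\sltwo$, since \eqref{eq:tce} then extends to $\Pbb^1$ by the identity theorem. This is clear if the Fatou set $\Fcal$ is empty. Otherwise, use a cutoff function to make $\xi$ a smooth field on $\Pbb^1$, without changing it near $\Julia(f)$. The Beltrami differential $\mu:=\bar\partial\xi$ has compact support in $\Fcal$. For a holomorphic quadratic differential $Q$ on $\Fcal$, put
\[
I(Q):=\int_\Fcal\mu\,Q .
\]

The section $\sigma:=\xi\circ f-f'\xi-v$ of $f^*T\Pbb^1$ is holomorphic near $\Julia(f)$ and vanishes on $\Julia(f)$. So it has compact support in $\Fcal$. Moreover $\bar\partial\sigma=(\mu\circ f)\overline{f'}-f'\mu$. Stokes' theorem for the compactly supported form $\sigma\,(Q\circ f)\,f'\,dz$ gives
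\[
\int_\Fcal\big((\mu Q)\circ f\big)\,|f'|^2=\int_\Fcal\mu\,(Q\circ f)\,(f')^2 .
\]
As $f\from\Fcal\to\Fcal$ has degree $d$, this says that $I(f^*Q)=d\cdot I(Q)$.

Take distinct points $x_1,\dots,x_4\in\Julia(f)$, and let $Q\neq0$ be a rational quadratic differential whose only poles are simple poles at these points. Let $\rho$ be the hyperbolic metric of $\Pbb^1\setminus\{x_1,\dots,x_4\}$, and let $\rho_\Fcal$ be that of $\Fcal$. Near a puncture, $\rho$ is comparable to $|dz|/(|z|\log(1/|z|))$. Hence $|Q|\le M\rho^2$ for some constant $M$. By the Schwarz lemma, $|(f^n)^*Q|\le M\rho_\Fcal^2$ on $\Fcal$ for all $n$. Therefore
\[
|I(Q)|=d^{-n}\,|I((f^n)^*Q)|\le M d^{-n}\int_\Fcal|\mu|\,\rho_\Fcal^2\longrightarrow0 .
\]
So $I(Q)=0$. By the Cauchy--Pompeiu formula, the residues of the form $\xi Q$ at $x_1,\dots,x_4$ have sum zero.

Fix $x_1,x_2,x_3$, and let $\xi_0\in\sltwo$ agree with $\xi$ at these points. The residues of $\xi_0Q$ also have sum zero, so $\xi(x_4)=\xi_0(x_4)$. Since $x_4$ is arbitrary, $\xi=\xi_0$ on $\Julia(f)$.
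\end{proof}

\subsection{Poincar\'e functions and transition maps}\label{sec:poincare}
Until the end of Section \ref{sec:velocity}, we fix $f,v,U,\kappa,\kappa'$ as in Theorem \ref{thm:rigid}(3), and a holomorphic family $(f_t)$ with $\dot f=v$. If $\Julia(f)$ lies in a circle, we take the circle to be $\widehat\Rbb$ and \emph{assume in addition that $v$ is real}. We then choose $f_t$ real for real $t$.

Only finitely many periodic points lie on the orbits of critical points. Remove them, and $\infty$, from $U$. By Theorem \ref{thm:EvS}, there is a repelling periodic point $p\in U$ for which one of the following holds.
\begin{enumerate}
\item[(I)] The multiplier of $p$ is not real.
\item[(II)] $\Julia(f)\subset\widehat\Rbb$.
\item[(III)] $f$ is a Latt\`es map.
\end{enumerate}
Let $q$ be the period of $p$, let $p_t$ be its continuation, and put $g_t:=f_t^q$ and $\lambda_t:=g_t'(p_t)$. The \emph{Poincar\'e function} $\psi_t\from\Cbb\to\Pbb^1$ is determined by
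\[
g_t(\psi_t(z))=\psi_t(\lambda_tz),\qquad\psi_t(0)=p_t,\qquad\psi_t'(0)=1 .
\]
It is holomorphic in $(t,z)$, and $\psi(\Cbb)\supset\Julia(f)$. Define
\[
\Ocal:=\bigcup_{n\ge0}g^{-n}(p),\qquad W:=\psi^{-1}(p),\qquad E:=\psi^{-1}(\Ocal)=\bigcup_{n\ge0}\lambda^{-n}W .
\]
Then $\lambda W\subset W$ and $\lambda E=E$. The set $\Ocal$ is dense in $\Julia(f)$, so $E$ has no isolated points and $W$ is infinite. By the choice of $p$, the map $g$ has no critical point in $\Ocal$. Writing $\psi(z)=g^n(\psi(\lambda^{-n}z))$ with $n$ large, we see that $\psi'\ne0$ on $E$.

By the implicit function theorem, each $x\in g^{-n}(p)$ has a continuation $x_t$ with $g_t^n(x_t)=p_t$. Likewise each $z\in E$ has a continuation $z_t$ with $\psi_t(z_t)=(\psi(z))_t$. These are germs at $t=0$, and $(\lambda z)_t=\lambda_tz_t$. We define the \emph{velocities} $\eta(x):=\dot x$ and $\zeta(z):=\dot z$. The field $\eta$ solves $\dot g$ on $\Ocal$, and for $z\in E$ we have
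\begin{equation}\label{eq:vel}
\eta(\psi(z))=\dot\psi(z)+\psi'(z)\zeta(z),\qquad\zeta(\lambda z)=\lambda\zeta(z)+\dot\lambda z .
\end{equation}

\begin{defn}[Transitions]
Let $z,z'\in E$ satisfy $\psi(z)=\psi(z')$. The \emph{transition} from $z$ to $z'$ is the holomorphic germ $\gamma$ at $z$ with $\gamma(z)=z'$ and $\psi\circ\gamma=\psi$. It extends uniquely to a holomorphic family of germs $\gamma_t$ with $\psi_t\circ\gamma_t=\psi_t$, and $\gamma_t(z_t)=z'_t$. For $w\in W$, we write $\gamma_w$ for the transition from $0$ to $w$.
\end{defn}

The germ of a transition at any nearby point of $E$ is again a transition. If $\gamma$ is the transition from $z$ to $z'$, then $u\mapsto\lambda\gamma(u/\lambda)$ is the transition from $\lambda z$ to $\lambda z'$, and its family is $u\mapsto\lambda_t\gamma_t(u/\lambda_t)$. Consequently,
\begin{equation}\label{eq:factor}
\text{every transition is conjugate by a power of $\lambda$ to some $\gamma_{w'}\circ\gamma_w^{-1}$, with $w,w'\in W$.}
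\end{equation}

In Case (II), $\psi_t$ is real for real $t$. Since $\psi$ is injective near $0$ and $\lambda E=E$, we have $E\subset\Rbb$. By uniqueness, $z_t$ and $\gamma_t$ are real for real $t$. In particular $\zeta$ is real.

In Case (III), $p$ is not a critical value of $\wp$, so $\psi$ is $\wp$ precomposed with an affine map. Thus $\psi$ is doubly periodic, and all transitions are affine.

For a non-vanishing holomorphic germ $t\mapsto c_t$, put
\[
L[c_t]:=\re(\dot c/c)-\kappa\log|c| .
\]
This functional turns products into sums. Our hypothesis says that $L[\lambda_C(f_t)]=\kappa'|C|$ for every repelling cycle $C$ that meets $U$.

\begin{lem}\label{lem:key}
If $\gamma$ is a transition at $z\in E$, then $L[\gamma_t'(z_t)]=0$.
\end{lem}
\begin{proof}
Conjugation by $\lambda_t$ does not change $\gamma_t'(z_t)$. By \eqref{eq:factor} and the chain rule, we may therefore assume that $z=0$.

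Choose $\epsilon>0$ such that $\gamma_t(u)$ is defined and bounded for $|t|,|u|\le\epsilon$, and $|\lambda_t|>1$ for $|t|\le\epsilon$. For large $n$, the map $\lambda_t^{-n}\gamma_t$ sends the disk $|u|\le\epsilon$ into its interior. Its fixed point $u_{n,t}$ is holomorphic in $t$ and tends to $0$ uniformly as $n\to\infty$. The identity
\[
g_t^n\circ\psi_t\circ(\lambda_t^{-n}\gamma_t)=\psi_t
\]
shows that $\psi_t(u_{n,t})$ is a fixed point of $g_t^n$ with multiplier $\lambda_t^n/\gamma_t'(u_{n,t})$. For large $n$ and $t=0$, this point is repelling and lies in $U$.

If $C$ is its cycle under $f$, then this multiplier equals $\lambda_C(f_t)^{nq/|C|}$. So $L$ takes the value $nq\kappa'$ on it. Also $L[\lambda_t^n]=nq\kappa'$, because $p\in U$. Hence $L[\gamma_t'(u_{n,t})]=0$. As $n\to\infty$, the functions $\gamma_t'(u_{n,t})$ converge uniformly in $t$ to $\gamma_t'(0)$, and so their derivatives at $t=0$ converge too.
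\end{proof}

\subsection{The velocity in the linearizing coordinate}\label{sec:velocity}
Let $\Gamma$ be the group of affine maps $\gamma$ of $\Cbb$ with $\psi\circ\gamma=\psi$, and let $\Lambda\subset\Cbb$ be its subgroup of translations.

\begin{prop}\label{prop:linear}
There are $a,b\in\Cbb$ such that $\zeta(z)=az+b\bar z$ for all $z\in E$. If $b\ne0$, then $\Lambda$ is a lattice of rank two and $\psi$ induces an isomorphism $\Cbb/\Gamma\to\Pbb^1$.
\end{prop}
\begin{proof}
{\it (Step 1) Suppose that some transition is not affine.} We are then in Case (I) or (II). Since $E$ has no isolated points, some transition has non-zero second derivative at its base point. By \eqref{eq:factor}, there is $\gamma=\gamma_w$ with $\gamma''(0)\ne0$. Near $0$, put
\[
\tau_t:=\log\gamma_t',\qquad\varphi:=\dot\tau-\kappa\tau,\qquad\ell:=\dot\lambda/\lambda .
\]
Thus $\tau'(0)\neq0$. Lemma \ref{lem:key} at $0$ says that $\re\varphi(0)=0$.

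Fix $z\in E\setminus\{0\}$. The point $\lambda^{-n}z$ has continuation $\lambda_t^{-n}z_t$, and hence velocity $\lambda^{-n}(\zeta(z)-n\ell z)$. For large $n$, Lemma \ref{lem:key} at this point gives
\[
\re\Big[\varphi(\lambda^{-n}z)+\tau'(\lambda^{-n}z)\,\lambda^{-n}\big(\zeta(z)-n\ell z\big)\Big]=0 .
\]
Expand $\varphi$ and $\tau'$ at $0$, multiply by $|\lambda|^n$, and write $\theta:=\arg\lambda$. We obtain
\begin{equation}\label{eq:AB}
\re\big[e^{-in\theta}(A-nB)\big]=O(n|\lambda|^{-n}),
\end{equation}
where $A:=\varphi'(0)z+\tau'(0)\zeta(z)$ and $B:=\tau'(0)\ell z$.

In Case (I), $e^{i\theta}$ is not real, so $|c|\le\mathrm{const}\cdot(|\re c|+|\re(e^{-i\theta}c)|)$ for all $c\in\Cbb$. Hence $\re(e^{-in\theta}c)\to0$ implies $c=0$. In Case (II) the same implication holds for real $c$, and $A$ and $B$ are real. In both cases, dividing \eqref{eq:AB} by $n$ gives $B=0$, and then \eqref{eq:AB} gives $A=0$. Thus $\zeta(z)=az$ with $a=-\varphi'(0)/\tau'(0)$. This also holds at $z=0$.

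\smallskip
{\it (Step 2) Suppose that all transitions are affine. We describe $\Gamma$.} The transitions extend to elements of $\Gamma$, so $\Gamma$ acts transitively on $W$. It acts freely there, because $\psi'\ne0$ on $W$. The fibers of $\psi$ have no accumulation point in $\Cbb$. It follows that $|\gamma'|=1$ for all $\gamma\in\Gamma$, and that $\Gamma$ is discrete.

Since $W$ is infinite, $\Gamma$ is an infinite discrete group of Euclidean isometries. So $\Lambda$ has rank one or two and has finite index in $\Gamma$. In particular, $W$ is a finite union of $\Lambda$-orbits. The equation $\psi(\lambda z)=g(\psi(z))$ shows that $\lambda\Lambda\subset\Lambda$.

If the rank is one, then $\lambda$ is an integer and $\psi$ is not doubly periodic, so we are in Case (II). If the rank is two, then $E\supset\bigcup_n\lambda^{-n}\Lambda$ is dense in $\Cbb$. Moreover, $\psi$ then induces a holomorphic map from the compact surface $\Cbb/\Gamma$ to $\Pbb^1$, under which $p$ has a single, simple preimage. This map is an isomorphism.

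\smallskip
{\it (Step 3) We compute $\zeta$ in the situation of Step 2.} For $\omega\in\Lambda$, the translation $\gamma(z)=z+\omega$ is a transition at every point of $E$. Differentiating $\psi_t\circ\gamma_t=\psi_t$ shows that $\dot\gamma$ is always the germ of one meromorphic function on $\Cbb$, namely
\[
Y_\omega(z):=\frac{\dot\psi(z)-\dot\psi(z+\omega)}{\psi'(z)} .
\]
Since $\gamma'\equiv1$, Lemma \ref{lem:key} gives $\re Y_\omega'=0$ on $E$. In rank two, $E$ is dense, so $Y_\omega'$ is constant. In rank one, $Y_\omega'$ is also real on $E$, so it vanishes on $E$ and hence identically. In both cases $Y_\omega(z)=\beta(\omega)z+\alpha(\omega)$ for some constants $\alpha(\omega)$ and $\beta(\omega)$.

Composing transitions, and conjugating them by $\lambda_t$, we get
\[
Y_{\omega+\omega'}(z)=Y_\omega(z+\omega')+Y_{\omega'}(z),\qquad Y_{\lambda\omega}(\lambda z)=\lambda Y_\omega(z)+\dot\lambda\,\omega .
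\]
So $\beta$ is additive and $\beta(\lambda\omega)=\beta(\omega)$. The subgroup $(\lambda-1)\Lambda$ has finite index in $\Lambda$, and therefore $\beta=0$. Now $\alpha$ is additive. Thus $\alpha(\omega)=a\omega+b\bar\omega$ for some $a,b\in\Cbb$, where we take $b=0$ in rank one. The second identity becomes
\[
b(\bar\lambda-\lambda)\,\bar\omega=\dot\lambda\,\omega\qquad\text{for all }\omega\in\Lambda .
\]
In rank two, $\omega$ and $\bar\omega$ are linearly independent functions on $\Lambda$. So in either rank, $\dot\lambda=0$ and $b\bar\lambda=b\lambda$.

Put $e(z):=\zeta(z)-az-b\bar z$ for $z\in E$. Differentiating $\gamma_t(z_t)=(z+\omega)_t$ gives $\zeta(z+\omega)=\zeta(z)+\alpha(\omega)$. So $e$ is $\Lambda$-periodic, and hence bounded on $W$. By \eqref{eq:vel}, $e(\lambda z)=\lambda e(z)$. Since $\lambda W\subset W$ and $|\lambda|>1$, the function $e$ vanishes on $W$, and then on all of $E$.
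\end{proof}

\subsection{Proofs of Theorem \ref{thm:rigid} and Corollary \ref{cor:coord}}\label{sec:proofrigid}
\begin{proof}[Proof of Theorem \ref{thm:rigid}]
{\it (1) implies (2).} Multipliers are constant on conjugacy classes and along flexible Latt\`es families. Suppose that $\Julia(f)\subset\widehat\Rbb$ and that $v$ is real. Repelling periodic points stay real under real perturbations, so $D\log\lambda_C(v)$ is real. Hence $D\log|\lambda_C|(iv)=\re\big(i\,D\log\lambda_C(v)\big)=0$.

It is clear that (2) implies (3).

\smallskip
{\it (3) implies (1).} If $\Julia(f)\subset\widehat\Rbb$, write $v=v_1+iv_2$ with $v_1,v_2$ real. The vector $iv_2$ lies in $N_f$ and satisfies (2), so we may replace $v$ by $v_1$. We are now in the setting of Section \ref{sec:poincare}. With $a,b$ from Proposition \ref{prop:linear}, define a section of $\psi^*T\Pbb^1$ over $\Cbb$ by
\[
\Xi(z):=\dot\psi(z)+\psi'(z)(az+b\bar z).
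\]
By \eqref{eq:vel}, $\Xi=\eta\circ\psi$ on $E$.

Suppose first that $b=0$, so that $\Xi$ is holomorphic. Given $x\in\Julia(f)$, choose $z\in\psi^{-1}(x)$. For $y$ near $x$, average $\Xi$ over the $\psi$-preimages of $y$ near $z$, counted with multiplicity. The result is a holomorphic vector field near $x$ that agrees with $\eta$ on $\Ocal$. Since $\Ocal$ accumulates at every point of $\Julia(f)$, these germs glue to a holomorphic field $\xi$ on a neighborhood of $\Julia(f)$. By continuity, $\xi$ solves $\dot g$ on $\Julia(f)$. Lemma \ref{lem:iterate} and Proposition \ref{prop:liouville} now give $v\in\Triv_f$.

Suppose next that $b\ne0$. Then $E$ is dense in $\Cbb$, and $\Julia(f)=\Pbb^1$. The section $\Xi$ is $\Gamma$-invariant on $E$, and hence everywhere. So $\Xi=\xi\circ\psi$ for a continuous field $\xi$ on $\Pbb^1\cong\Cbb/\Gamma$. This field solves $\dot g$ on $\Pbb^1$, and so it solves $v$ by Lemma \ref{lem:iterate}. Off a finite set it is smooth, and $\mu:=\bar\partial\xi$ satisfies
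\[
\psi^*\mu=b\,\frac{d\bar z}{dz}.
\]
Applying $\bar\partial$ to \eqref{eq:tce} gives $f^*\mu=\mu$.

It follows that each $\gamma\in\Gamma$ preserves $d\bar z/dz$, so $\gamma'=\pm1$. The value $-1$ occurs, because $\Cbb/\Gamma$ is a sphere. A local holomorphic lift $R$ of $f$, with $\psi\circ R=f\circ\psi$, also preserves $d\bar z/dz$. So $R'$ is real, hence constant, and the identity $\psi\circ R=f\circ\psi$ holds on $\Cbb$. This identity gives $R'\Lambda\subset\Lambda$, so $R'$ is an integer.

Thus $f$ is a flexible Latt\`es map and $\mu=b\mu_L$. In the notation of Section \ref{sec:deform}, the field $\xi-b\dot w$ is continuous, and it is holomorphic off a finite set. It therefore lies in $\sltwo$. It solves $v-bv_L$, so $v\in N_f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:coord}]
If $D\lambda_C(v)=0$ for all repelling cycles $C$, then both $v$ and $iv$ lie in $N_f$. By \eqref{eq:Nf} and the definition of $N_f$, we get $v\in\Triv_f$. So the forms $D\lambda_C$ span the dual of $T_f\Rat_d/\Triv_f$. Choose a basis among them and apply the inverse function theorem.

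The other two statements follow in the same way from the real forms $D\log|\lambda_C|$. Their common kernel is $\Triv_f$ if $\Julia(f)$ does not lie in a circle. For a Blaschke product, \eqref{eq:Nf} shows that the real vectors in their common kernel lie in $\Triv_f$.
\end{proof}

\section{Proofs of Theorems \ref{thm:WP} and \ref{thm:pressure} and of Corollary \ref{cor:psh}}
We keep the notation of Section \ref{sec:pressure}. Note that the sum of $\phi_t$ over a cycle $C\subset\Julia(f)$ is $\log|\lambda_C(f_t)|$.

\begin{proof}[Proof of Theorem \ref{thm:pressure}]
Let $v\in T_f\Rat_d$ represent $\vec v$, and suppose that $\|\vec v\|_\Pcal=0$. By \eqref{eq:mean}, the function $\dot\delta\phi+\delta\dot\phi$ has mean zero. So its sum over every cycle vanishes, that is,
\[
D\log|\lambda_C|(v)=-\frac{\dot\delta}{\delta}\,\log|\lambda_C(f)|
\]
for every repelling cycle $C$. By Theorem \ref{thm:rigid}, $v\in N_f$. A hyperbolic map is not a Latt\`es map, and $v\notin\Triv_f$. Hence $\Julia(f)$ lies in a circle and $\vec v$ is pure bending.

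Conversely, if $\vec v$ is pure bending, then $\dot\phi$ has sum zero over every cycle and is a coboundary. Then $\dot\delta=0$ by \eqref{eq:mean}, and so $\|\vec v\|_\Pcal=0$.

Finally, the Julia set of a quasi-Blaschke product is a Jordan curve, so it lies in a circle only when $[f]\in\Bcal_d^{fm}$. At such a point, the vectors in $T_{[f]}\Bcal_d^{fm}$ are real. By counting dimensions, they are all the real vectors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:WP}]
A vector $\vec v\in T\Bcal_d^{fm}$ is real, and by \eqref{eq:Nf} a non-zero real vector is not pure bending. So $\|\vec v\|_{WP}=\frac12\|\vec v\|_\Pcal>0$ for $\vec v\ne0$, by Theorem \ref{thm:pressure}. The metric is real-analytic because $\Pcal$ and $\phi_t$ are.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:psh}]
We use a computation of the kind made in \cite{Bri10}. Let $(f_t)$ be a holomorphic family tangent to $\vec v\ne0$. Differentiate $\Pcal(-\delta_t\phi_t)=0$ twice along the real axis and use \eqref{eq:mean}. This gives
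\[
\|\vec v\|_\Pcal^2=\frac{\ddot\delta}{\delta}-\frac{2\dot\delta^2}{\delta^2}+\frac1\chi\int\ddot\phi\,dm .
\]
The same formula along the imaginary axis computes $\|i\vec v\|_\Pcal^2$. Since $\phi_t$ is harmonic in $t$, the two integrals cancel in the sum, and
\[
\|\vec v\|_\Pcal^2+\|i\vec v\|_\Pcal^2=\delta\cdot\Delta_t\big|_{t=0}\big(-1/\delta_t\big).
\]
The left side is positive by Theorem \ref{thm:pressure} and \eqref{eq:Nf}. The functions $\log\delta$ and $\delta$ are convex functions of $-1/\delta$ with positive derivative, so they are strictly plurisubharmonic too.
\end{proof}

\section{Proof of Theorem \ref{thm:kahler}}\label{sec:kahler}
A Hermitian metric in complex dimension one is K\"ahler, so we assume that $d\ge3$. We first describe $\Theta$ near $z^d$, and then compute the torsion at that point.

\subsection{Holomorphic coordinates near $z^d$}
The polynomials $P_x(z):=z^d+\sum_{s=1}^{d-1}x_sz^{d-s}$, with $x\in\Cbb^{d-1}$ small, form a holomorphic chart of $\Hcal_d^{fm}$. Thus $x$ is a holomorphic coordinate on $\Bcal_d^{fm}$. By Theorem \ref{thm:HLP}, the class $\Theta(P_x,P_{\bar y})$ depends holomorphically on $(x,y)$. Placing its attracting fixed points at $0$ and $\infty$ and rescaling, we represent it by
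\[
F_{x,y}(z)=z^d\,\frac{1+\sum_{s=1}^{d-1}a_sz^{-s}}{1+\sum_{s=1}^{d-1}b_sz^{s}},
\]
where $a_s$ and $b_s$ are holomorphic in $(x,y)$ and vanish at the origin. We have
\[
F_{x,0}=P_x,\qquad F_{0,y}(z)=\frac{z^d}{1+\sum_s y_sz^s}.
\]
The map $F_{x,\bar x}$ is linearly conjugate to the Blaschke product with coordinate $x$.

\begin{lem}\label{lem:b}
For $y=(y_1,0,\dots,0)$, we have $b_2=\dots=b_{d-1}=0$ and $b_1=y_1+O(y_1^2)$, for every small $x$.
\end{lem}
\begin{proof}
Let $y_1\ne0$. By Theorem \ref{thm:HLP}(1), there is a conformal conjugacy $H$ from $F_{0,y}$ to $F_{x,y}$ between their basins of $\infty$. Write $H(z)=cz+O(1)$ near $\infty$. The map $F_{0,y}$ has local degree $d-1$ at $\infty$, and so $F_{x,y}$ does too. Thus $b_2=\dots=b_{d-1}=0$. Comparing leading terms in $H\circ F_{0,y}=F_{x,y}\circ H$ gives $b_1=c^{d-2}y_1$.

The number $|c|$ is the ratio of the logarithmic capacities of the Jordan curves $\Julia(F_{x,y})$ and $\Julia(F_{0,y})$. As $y_1\to0$, these curves converge uniformly to $\Julia(P_x)$ and to the unit circle $S^1$. Both limits have capacity one, since $P_x$ is monic. By Carath\'eodory's kernel theorem, $|c|\to1$. Hence the holomorphic function $x\mapsto(\partial b_1/\partial y_1)(x,0)$ has modulus one. It is therefore constant, and its value at $x=0$ is $1$.
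\end{proof}

Put $\Dz:=z\,\partial/\partial z$, and write $F_{x,y}=z^de^{u}$ near $S^1$, with $u$ small. In what follows, subscripts $x_s$ and $y_r$ denote partial derivatives. By Lemma \ref{lem:b}, at the origin
\begin{equation}\label{eq:u}
u_{x_s}=z^{-s},\qquad u_{y_1}=-z,\qquad u_{x_sy_1}\text{ is a polynomial in }1/z .
\end{equation}

Write the conjugacy from $z^d$ on $S^1$ to $F_{x,y}$ on its Julia set as $z\mapsto ze^{k(z)}$. Then
\[
k(z^d)-d\,k(z)=u(ze^{k(z)}).
\]
The linear operator on the left is invertible on the H\"older space $C^{1/2}(S^1)$, because composition with $z^d$ has norm at most $\sqrt d$. By the implicit function theorem, $k\in C^{1/2}(S^1)$ is holomorphic in $(x,y)$. At the origin,
\begin{equation}\label{eq:k}
k_{x_s}=-\sum_{n\ge0}d^{-n-1}z^{-sd^n},\qquad k_{y_1}=\sum_{n\ge0}d^{-n-1}z^{d^n}.
\end{equation}
Finally, define
\[
\Phi(z):=\log\big(d+(\Dz u)(ze^{k(z)})\big),
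\]
which is holomorphic in $(x,y)$ with values in $C^{1/2}(S^1)$. We have $d+\Dz u=zF_{x,y}'/F_{x,y}$, and a Blaschke product $f$ satisfies $zf'/f=|f'|$ on $S^1$. So on the diagonal $y=\bar x$, the function $\Phi$ is the potential $\phi$ of Section \ref{sec:pressure}, transported to $(S^1,z^d)$.

\subsection{The torsion at $z^d$}
\begin{proof}[Proof of Theorem \ref{thm:kahler}]
Extend the derivatives of $\Pcal$ complex-multilinearly. By Theorem \ref{thm:HLP}(2), the metric is Hermitian. Up to a constant factor, its coefficients are
\[
G_{j\bar r}(x)=\frac{1}{\chi(x)}\,D^2\Pcal_{-\Phi}\big(\Phi_{x_j},\Phi_{y_r}\big)\Big|_{y=\bar x}.
\]
If it is K\"ahler, then $\partial G_{j\bar r}/\partial x_s$ is symmetric in $j$ and $s$.

Since $\Pcal(-\Phi)=0$ on the diagonal, $\chi(x)$ is the entropy of the equilibrium state. So $\chi\le\log d$, with equality at $x=0$, and the differential of $\chi$ vanishes there. At the origin, therefore,
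\[
(\log d)\,\frac{\partial G_{j\bar1}}{\partial x_s}=-D^3\Pcal\big(\Phi_{x_s},\Phi_{x_j},\Phi_{y_1}\big)+\Cov\big(\Phi_{x_sx_j},\Phi_{y_1}\big)+\Cov\big(\Phi_{x_j},\Phi_{x_sy_1}\big).
\]
Here $\Cov$ refers to Lebesgue measure on $S^1$. The first two terms are symmetric in $j$ and $s$. We compute the third when $j+s=d$.

At the origin we have $\Phi_{x_j}=-\frac jd\,z^{-j}$ and
\[
\Phi_{x_sy_1}=\frac1d\Big(\Dz u_{x_sy_1}+k_{x_s}\Dz^2u_{y_1}+k_{y_1}\Dz^2u_{x_s}\Big)-\frac1{d^2}\,\Dz u_{x_s}\,\Dz u_{y_1}.
\]
By \eqref{eq:u} and \eqref{eq:k}, the only term that contains positive powers of $z$ is
\[
\frac1d\,k_{y_1}\Dz^2u_{x_s}=s^2\sum_{n\ge0}d^{-n-2}z^{d^n-s}.
\]
For a H\"older function $\varphi$ with Fourier coefficients $\widehat\varphi$, and for $1\le j\le d-1$,
\[
\Cov(z^{-j},\varphi)=\sum_{l\ge0}\int z^{-jd^l}\varphi(z)\,dm+\sum_{l\ge1}\int z^{-j}\varphi(z^{d^l})\,dm=\sum_{l\ge0}\widehat\varphi(jd^l),
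\]
because $d$ does not divide $j$. The equation $d^n-s=jd^l$ forces $n\ge1$. Its left side is then not divisible by $d$, so $l=0$. As $j+s=d$, we get $n=1$. Hence
\[
\Cov\big(\Phi_{x_j},\Phi_{x_sy_1}\big)=-\frac{js^2}{d^4}.
\]
Taking $\{j,s\}=\{1,d-1\}$, we conclude that at $z^d$
\[
\frac{\partial G_{d-1,\bar1}}{\partial x_1}-\frac{\partial G_{1,\bar1}}{\partial x_{d-1}}=\frac{(d-1)(d-2)}{d^4\log d}\ne0 .
\]
So the metric is not K\"ahler.
\end{proof}

\end{document}
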